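\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\step}[2]{\par\noindent\underline{Step #1}. (#2)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Wu}{\mathcal{W}}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A single HCP Wulff crystal for Yukawa hard spheres]{Emergence of a single HCP Wulff crystal from hard spheres with Yukawa attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ hard spheres in $\R^3$ that are not confined to any lattice and attract each other through the Yukawa pair potential $-e^{-\kappa r}/r$. For every sufficiently small fixed $\kappa>0$ we show that the hexagonal close packing minimizes the energy per particle and that the minimal energy has a surface term of order $N^{2/3}$. As $N\to\infty$, ground states become a single HCP crystal filling a Wulff shape. The proof combines the local inequality behind the Kepler conjecture with a new scale-invariant rigidity theorem, which allows for elastic strain, cracks and dislocations at the same time.
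\end{abstract}

\keywords{Crystallization, Wulff shape, hard spheres, Yukawa potential, Kepler conjecture, rigidity, compensated compactness}
\maketitle

\section{Introduction}

At zero temperature a large collection of identical atoms is expected to settle on a periodic lattice and to fill a definite macroscopic shape. The crystallization problem \cite{BL} asks to derive both facts by minimizing an energy
\begin{align*}
\mathcal E(X)=\frac12\sum_{x,y\in X,\ x\ne y}V(|x-y|)
\end{align*}
over all sets $X$ of $N$ points.

In the plane this has been done for sticky discs. Their ground states lie on the triangular lattice \cite{HR} and converge to a hexagon \cite{AFS}, and their low energy states are polycrystals \cite{FKS}. The optimal energy per particle is known for many other planar potentials \cite{Th,OAI}.

In three dimensions much less is available. Flatley and Theil \cite{FT} determine the energy per particle with the help of a three-body term. S\"ut\H{o} \cite{Su} finds lattices among the highly degenerate ground states of band-limited potentials. Kubin and Ponsiglione \cite{KP} derive continuum limits for hard spheres with Riesz attraction, without identifying the microscopic arrangement. Results on Wulff shapes and polycrystals build the lattice into the model. Cicalese, Kreutz and Leonardi \cite{CKL} compute the Wulff crystals of sticky spheres confined to the face-centered cubic (FCC) or the hexagonal close-packed (HCP) lattice. Kreutz and Ziereis \cite{KZ} obtain polycrystals from many-body cell energies that, by assumption, vanish on a given lattice and are bounded away from zero otherwise. We know of no published result in which the lattice, its coherence across the whole cluster, and the Wulff shape are all derived from a pair potential in $\R^3$.

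In this paper we prove such a result for the hard-core attractive Yukawa potential
\begin{align}\label{eq:V}
V(r)=\begin{cases}+\infty&\text{if } r<1,\\ -e^{-\kappa r}/r&\text{if } r\ge1,\end{cases}
\end{align}
a standard model of simple fluids and colloids. The parameter $\kappa>0$ is small but does not depend on $N$. In Theorems \ref{thm:cryst} and \ref{thm:main} we show that
\begin{align*}
\inf_{\#X=N}\mathcal E(X)=e_{\rm HCP}N+s_\kappa N^{2/3}+o(N^{2/3}),\qquad s_\kappa>0,
\end{align*}
where $e_{\rm HCP}$ is the energy per particle of the HCP lattice. Moreover, all but $o(N)$ atoms of a ground state lie within $o(1)$ of one copy of this lattice, and the rescaled ground states converge to the Wulff shape of a surface tension given by a cell formula.

The mechanism is a separation of scales. The attraction creates an isotropic surface tension of order $\kappa^{-3}$ and a pressure of order $\kappa^{-2}$. By the Hales--Ferguson theorem \cite{FH,Hales}, the pressure penalizes every deviation from close packing. The anisotropic part of the surface tension is only $O(\kappa^{-1})$, however the surface reconstructs. A change of orientation therefore costs more than it can gain. Finally, the short-range part of $V$ selects the HCP stacking, with an energy of order one per misplaced atom.

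Two difficulties arise. First, the energy has no gap, so grains may be strained and may contain dislocations. To compare a grain with an exact lattice we need its positions, and not only its orientation, to be rigid as soon as the energy in a ball of radius $r$ is $o(r^2)$. Rigidity results for fracture \cite{CGP} and for incompatible fields \cite{LL,CG} do not control positions on the atomic scale. Theorem \ref{thm:rigidity} does. It rests on an exact conservation law for Bragg phases and on compensated compactness \cite{Mu,Ta}, in the spirit of the entropy method of \cite{DKMO}. Second, twin planes change the orientation without loss of density, and the orientations reached by repeated twinning are dense. We control them by using that twin planes cannot cross.

The threshold for $\kappa$ is not explicit, and the Wulff shape is determined explicitly only up to a relative error $O(\kappa^2)$. The method does not reach the opposite, sticky limit of \eqref{eq:V}, where the unconstrained surface problem remains open \cite{BK,St}.

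Section \ref{sec:setting} contains the model and the main results. In Section \ref{sec:cryst} we prove crystallization. In Section \ref{sec:coarse} we pass to the continuum and identify the minimizers. The rigidity results used there are proved in Section \ref{sec:rigidity}.

\section{Setting and Notation}\label{sec:setting}

The letters $c,C,R_0$ denote positive constants that may change from line to line. They do not depend on $\kappa\in(0,1]$ unless a subscript says so. We write $(A)_r=A+B_r$, and $Q^\nu_T$ for a cube of side $T$, centered at $0$, with a face orthogonal to $\nu\in\mathbb S^2$. For $BV$ functions we follow \cite{AFP}.

A \emph{packing} is a set $X\subset\R^3$ whose points, the \emph{atoms}, have mutual distances at least $1$. It is \emph{saturated} if no point can be added. The Voronoi cell of $x\in X$ is $\V(x)$, and two atoms are \emph{neighbors} if their distance is at most $5/4$. For $f\colon X\to[0,1]$ and $p\in\R^3$ we set
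\begin{align*}
\bar f(p)=\sum_{y\in X\cap B_{R_0}(p)}f(y),\qquad f^*(p)=\sum_{y\in X}(1+|p-y|)^{-5}f(y).
\end{align*}

\subsection*{Close packings}
Let $\mathcal T\subset e_3^\perp$ be the unit triangular lattice and $z_0$ the center of one of its triangles. A \emph{Barlow packing} is an isometric image of a stack of layers
\begin{align*}
\bigcup_{k\in\Z}\big(\mathcal T+s_kz_0+k\sqrt{2/3}\,e_3\big),\qquad s_0=0,\quad s_{k+1}-s_k=\pm1 .
\end{align*}
It has $\sqrt2$ atoms per unit volume. Constant signs give the FCC lattice. Alternating signs give the HCP lattice $\Lat$, whose lattice of periods is denoted by $\Lat_0$.

A \emph{pattern} is the set of the twelve vectors joining an atom of a Barlow packing to its neighbors. There are two kinds. A \emph{cubic} pattern (cuboctahedron) contains four regular hexagons centered at $0$, whose normals meet at the angle $\arccos\frac13$. A \emph{hexagonal} pattern (anticuboctahedron) contains exactly one, and its normal is the \emph{axis} of the pattern.

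The \emph{orientation} of a hexagonal pattern is the position of its hexagon. It is an element $[R]$ of $\mathcal O=O(3)/D_{6h}$, with $[I]$ corresponding to $\Lat$. We embed the compact manifold $\mathcal O$ in some $\R^q\setminus\{0\}$.

\subsection*{Defects}
For $x\in X$ let $d(x)$ be the Hausdorff distance from $\{y-x\colon y\text{ a neighbor of }x\}$ to the nearest pattern $P_x$, truncated at $1$. Define $h(x)\ge d(x)$ in the same way, using hexagonal patterns only. We set
\begin{align*}
D(X,A)=\sum_{x\in X\cap A}d(x),\qquad H(X,A)=\sum_{x\in X\cap A}h(x),
\end{align*}
and omit $A$ if $A=\R^3$.

An atom is \emph{regular} if $d(x)$ is below a small fixed constant. A regular atom is called cubic or hexagonal according to $P_x$, and it satisfies $\V(x)\subset B_1(x)$. The \emph{orientation field} $u_X$ equals the orientation of $P_x$ on the cell of each hexagonal atom $x$, and $0$ elsewhere.

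\subsection*{Definition of the energy}
Let $W(z)=e^{-\kappa|z|}/|z|$ and $w_0=\sum_{y\in\Lat\setminus\{0\}}W(y)$. The \emph{excess energy} is
\begin{align*}
E(X,A)=\sum_{x\in X\cap A}e(x),\qquad e(x)=w_0-\sum_{y\in X\setminus\{x\}}W(x-y).
\end{align*}
Thus $E(X)=2\mathcal E(X)+w_0\#X$ and $e_{\rm HCP}=-w_0/2$. For $N$ atoms the macroscopic length is $L=(N/\sqrt2)^{1/3}$, and the empirical measure is $\mu_N=\frac1N\sum_{x}\delta_{x/L}$.

\subsection*{The Wulff crystal}
For $\nu\in\mathbb S^2$ we define
\begin{align}\label{eq:cell}
\varphi_0(\nu)=\liminf_{T\to\infty}T^{-2}\inf E(X,Q_T^\nu).
\end{align}
The infimum runs over the choices of the cube, over $z\in\R^3$, and over all packings $X$ that agree with $(\Lat+z)\cap\{x\cdot\nu<0\}$ outside $Q^\nu_{T-\sqrt T}$. Inside, the atoms are unconstrained. The \emph{Wulff shape} is
\begin{align*}
\Wu=\{x\in\R^3\colon x\cdot\nu\le\varphi_0(\nu)\text{ for all }\nu\in\mathbb S^2\}.
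\end{align*}
It is invariant under $D_{6h}$. We denote by $\varphi\le\varphi_0$ its support function and by $\Wu_1$ its dilate of unit volume. Lemma \ref{lem:aniso} shows that $\partial\Wu$ lies within $C\kappa^{-1}$ of the sphere of radius $4\pi\kappa^{-3}$.

\subsection*{Main results}

\begin{theorem}[Crystallization]\label{thm:cryst}
If $\kappa$ is small enough, every finite packing satisfies
\begin{align*}
E(X)\ge c\big(\kappa^{-2}D(X)+H(X)\big).
\end{align*}
\end{theorem}

A \emph{polycrystal} is a map $u=\sum_i[R_i]\chi_{\Omega_i}$ with distinct orientations $[R_i]$ and disjoint grains $\Omega_i$ of finite total perimeter. We write $\Omega=\bigcup_i\Omega_i$ and $J=\bigcup_{i\ne j}\partial^*\Omega_i\cap\partial^*\Omega_j$.

\begin{theorem}\label{thm:coarse}
Let $\beta\ge1$ and let $\kappa$ be small enough, depending on $\beta$. Below, $X_N$ denotes a packing of $N$ atoms.
\begin{itemize}
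\item[i)] (Compactness) Assume $\sup_NL^{-2}E(X_N)<\infty$. Along a subsequence, $u_{X_N}(L\,\cdot)$ converges in $L^1_{\rm loc}$ to a polycrystal $u$, $\mu_N\overset*\rightharpoonup\chi_\Omega\,dx$, and $L^{-2}\sum_xe(x)\delta_{x/L}\overset*\rightharpoonup\mathfrak e$ for a finite measure $\mathfrak e\ge0$.
\item[ii)] (Liminf inequality) In this situation
\begin{align*}
\mathfrak e\ge\sum_i\varphi(R_i^T\nu_\Omega)\,\Ha\llcorner(\partial^*\Omega_i\cap\partial^*\Omega)+\beta\kappa^{-1}\Ha\llcorner J .
\end{align*}
\item[iii)] (Limsup inequality) There are $X_N$ with $\limsup_N L^{-2}E(X_N)\le3|\Wu|^{1/3}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Single Wulff crystal]\label{thm:main}
There is $\kappa_0>0$ such that for every $\kappa\in(0,\kappa_0]$
\begin{align*}
\inf_{\#X=N}\mathcal E(X)=-\frac{w_0}2N+\frac32|\Wu|^{1/3}\Big(\frac N{\sqrt2}\Big)^{2/3}+o(N^{2/3}).
\end{align*}
Let $X_N$ attain the infimum up to $o(N^{2/3})$. Then, after an isometry of each $X_N$,
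\begin{align*}
\mu_N\overset*\rightharpoonup\chi_{\Wu_1}dx,\qquad\frac1N\sum_{x\in X_N}\operatorname{dist}(x,\Lat)\to0,
\end{align*}
and $H(X_N,tL\Wu_1)=o(N^{2/3})$ for every $t\in(0,1)$.
\end{theorem}

\section{Proof of Theorem \ref{thm:cryst}}\label{sec:cryst}

We use the Kepler inequality to replace a packing by a density $\rho\le\sqrt2$, and then compare the energy with that of $\rho$. We begin with a quantitative form of the layer argument of \cite[Section 1.3]{DSP}.

\begin{lemma}[Local structure]\label{lem:local}
For each $x\in X$ there is a Barlow packing $\mathcal B_x\ni x$ with the following property. If $r\ge1$ and $t(r):=\max_{X\cap B_{Cr}(x)}d\le cr^{-2}$, then every point of $X$ or $\mathcal B_x$ in $B_r(x)$ lies within $Cr^2t(r)$ of the other set. Moreover, if $|f|+|\nabla f|\le(1+|z|)^{-20}$ for $|z|\ge\frac12$, then
\begin{align}\label{eq:compare}
\Big|\sum_{y\in X\setminus\{x\}}f(y-x)-\sum_{y\in\mathcal B_x\setminus\{x\}}f(y-x)\Big|\le Cd^*(x).
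\end{align}
The same holds with $h$ in place of $d$ and a copy of $\Lat$ in place of $\mathcal B_x$.
\end{lemma}

\begin{proof}
Two regular neighbors $y,y'$ have four common neighbors. Three of these form a chain of neighbors exactly when $y$ is hexagonal and $y'$ belongs to its hexagon. This condition is symmetric in $y$ and $y'$. Hence the hexagon of a hexagonal atom consists of hexagonal atoms with nearly the same hexagon. Similarly, neighboring cubic atoms have nearly the same pattern.

Take $r$ essentially maximal; if no $r$ is admissible, any $\mathcal B_x$ will do. If $B_{5r}(x)$ contains a hexagonal atom, we obtain a triangular layer of radius $30r$ through it. Otherwise we obtain a layer of radius $4r$ through $x$. The remaining neighbors of an atom in a layer sit over alternate triangles, and on each side the choice at one atom determines it at all others. So a layer of radius $s$ is flanked by two layers of radius $s-2$.

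Iterating, we map a piece of a Barlow packing into $X$, preserving neighbors. We position it so that its pattern at $x$ is $P_x$. For admissible $r'\le r$, each bond in $B_{Cr'}(x)$ adds an error $Ct(r')$ to the rotation and to the position, and $Cr'$ bonds give the stated bound. There is no room for further atoms, because Barlow packings have covering radius $1/\sqrt2$.

In \eqref{eq:compare}, the shell $r\le|y-x|<2r$ contributes at most $Cr^{-17}r^2t(4r)$. This follows from the matching if $4r$ is admissible and is trivial otherwise. Since $t(r)\le Cr^5d^*(x)$, we can sum over dyadic $r$.
\end{proof}

In particular, $|\V(x)|=2^{-1/2}+O(\bar d(x))$ for regular atoms, and
\begin{align}\label{eq:basic}
|e(x)|\le C_\kappa h^*(x),\qquad|Du_X|(A)\le CH(X,(A)_{R_0}).
\end{align}

We now recall the local form of the Kepler conjecture. Let $X$ be saturated, and put $\gamma(A)=4(|A\cap(X)_{1/2}|-\delta_{\rm oct}|A|)$. The constant $\delta_{\rm oct}\approx0.7209$ makes $\gamma$ vanish on the octahedra of a Barlow packing. Ferguson and Hales \cite[Sections 1--3]{FH} (see also \cite{Lag}) partition space into regions $\Delta$ of bounded diameter, boundedly many near each point. These are certain simplices with vertices in $X$ and one ``$V$-cell'' for each atom. They define bounded scores $\sigma(\Delta,x)$ that vanish unless $x$ is near $\Delta$ and satisfy $\sum_x\sigma(\Delta,x)=\gamma(\Delta)$.

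We need the actual definitions only where $X$ is close to a Barlow packing. There they read as follows.
\begin{itemize}
\item[(K1)] The simplices are the almost regular tetrahedra and the quarters into which some of the octahedra are cut along a diagonal. Their scores go to their vertices. Each score is a convex combination of the four numbers $\operatorname{vor}(\Delta,y)$, the analytic continuations of $\gamma(\Delta\cap\V(y))$ for the vertices $y$.
\item[(K2)] The $V$-cell of $x$ gives its whole score to $x$. It is the part of $\V(x)$ outside the simplices, up to a redistribution of the tips by which a Voronoi cell protrudes through the opposite face of a simplex.
\end{itemize}

\begin{theorem}[Hales, Ferguson]\label{thm:kepler}
In a saturated packing, $\sum_\Delta\sigma(\Delta,x)\le4(\pi/6-\delta_{\rm oct}/\sqrt2)$. For every $\tau>0$ this bound improves by a positive constant at all atoms with $d(x)\ge\tau$.
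\end{theorem}

The second assertion is the equality case. The score is a continuous function on a compact space of decomposition stars, and it is maximal only if the atoms within distance $1.255$ form a pattern \cite[Section 1, in particular Theorem 1.7]{Hales}.

\begin{proposition}\label{prop:flux}
For a saturated packing there is an antisymmetric function $a(x,y)$, vanishing for $|x-y|>R_0$, such that $|a(x,y)|\le C\bar d(x)$ and
\begin{align}\label{eq:flux}
|\V(x)|+\sum_ya(x,y)-\frac1{\sqrt2}\ge c\,d(x).
\end{align}
\end{proposition}

\begin{proof}
Fix a small $\tau$, and call $x$ clean if $d<\tau$ on $B_{R_0}(x)$.

\step{1}{Atoms that are not clean} For each $\Delta$ the numbers $\gamma(\Delta\cap\V(x))-\sigma(\Delta,x)$ add up to zero over $x$. They are $O(\bar d(x))$. Indeed, for a regular tetrahedron and for a quarter of a regular octahedron, the four numbers $\operatorname{vor}(\Delta,y)=\gamma(\Delta\cap\V(y))$ coincide and there are no tips. The bound thus follows from (K1), (K2) and Lemma \ref{lem:local}.

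Write these numbers as sums of antisymmetric terms, sum over $\Delta$ and divide by $4\delta_{\rm oct}$. Since $\gamma(\V(x))=4(\pi/6-\delta_{\rm oct}|\V(x)|)$, Theorem \ref{thm:kepler} makes the left side of \eqref{eq:flux} nonnegative, and at least $c$ where $d\ge\tau$. Each such atom passes a small fixed part of this surplus to all atoms within distance $R_0$. We obtain $a_1$ for which the left side is nonnegative, and at least $c$ at atoms that are not clean.

\step{2}{Clean atoms} A clean atom $x$ is surrounded by eight almost regular tetrahedra and six almost regular octahedra $\Delta$. They cover $\V(x)$, and each is covered by the Voronoi cells of its $n_\Delta$ vertices. Summing over all such polyhedra, set
\begin{align*}
a_2(x,y)=\sum_{\Delta\ni x,y}n_\Delta^{-1}\big(|\Delta\cap\V(y)|-|\Delta\cap\V(x)|\big)=O(\bar d(x)).
\end{align*}
For clean $x$ this gives $|\V(x)|+\sum_ya_2(x,y)=\sum_{\Delta\ni x}|\Delta|/n_\Delta$.

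Both polyhedra are infinitesimally rigid, so their shapes are smooth functions of the edge lengths $l_j\ge1$. At the regular shape the partial derivatives of the volume are equal by symmetry and positive by scaling. Hence the last sum is at least $2^{-1/2}+c\sum_j(l_j-1)\ge2^{-1/2}+c\,d(x)$. At the other atoms the left side of \eqref{eq:flux} is at least $-C$. We take $a=(1-t)a_1+ta_2$ with a small $t>0$.
\end{proof}

\begin{lemma}[Density]\label{lem:density}
Let $X$ be a finite packing and $\mu=\sum_{x\in X}\delta_x$. There is $\rho\colon\R^3\to[0,\sqrt2]$ such that, with $v=\sqrt2-\rho$:
\begin{itemize}
\item[(i)] $\int_{B_{R_0}(x)}\rho\ge c$ and $\int_{B_{R_0}(x)}v\ge c\,d(x)$ for all $x\in X$;
\item[(ii)] $\rho=0$ outside $(X)_{R_0}$ and $v\le C\bar d$ inside, and the oscillation and the total variation of $\rho$ on $B_1(p)$ are at most $C\bar d(p)$;
\item[(iii)] for every $f\in C^2(\R^3)$,
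\begin{align*}
|\langle\mu-\rho,f\rangle|\le C\sum_{x\in X}\Big(d(x)\sup_{B_{R_0}(x)}|\nabla f|+\sup_{B_{R_0}(x)}|\nabla^2f|\Big).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Add to $X$ the points of $\Lat$ at distance at least $1$ from it, and complete the result to a saturated packing $X'$. The atom of $X$ nearest to an added point is not regular. Therefore the defect $d'$ of $X'$ satisfies $d'\le C\bar d$. Apply Proposition \ref{prop:flux} to $X'$, with Voronoi cells taken in $X'$. For a small $c$ it gives
\begin{align*}
m_x:=\chi_X(x)-\sqrt2\sum_ya(x,y)\le M_x:=\sqrt2|\V(x)|-c\max\{d'(x),1-\chi_X(x)\},
\end{align*}
and $M_x\ge c$.

Among the antisymmetric functions that are pointwise bounded by $|a|$ and satisfy $m\le M$, choose one with least $\sum|a|$. Then $m_x\ge\min\{\chi_X(x),M_x\}$. Otherwise some $a(x,y)$ would be positive, and we could decrease it, which raises $m_x$ and lowers $m_y$.

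Set $\rho=m_x/|\V(x)|$ on $\V(x)$. Properties (i) and (ii) follow. For (iii) we write
\begin{align*}
\langle\mu-\rho,f\rangle=\frac1{\sqrt2}\sum_{x,y}a(x,y)\big(f(x)-f(y)\big)+\sum_xm_x\Big(f(x)-\fint_{\V(x)}f\Big)
\end{align*}
and use that the centroid of $\V(x)$ lies within $C\bar d(x)$ of $x$.
\end{proof}

The next lemma compares stackings by the usual Poisson summation over layers, cf.\ \cite{BP}.

\begin{lemma}[Stacking energy]\label{lem:stack}
The quantity $b(x)=w_0-\sum_{y\in\mathcal B_x\setminus\{x\}}W(y-x)$ satisfies $0\le b\le C$ and $h\le C(\bar b+\bar d)$. If $\mathcal B_x$ agrees with a copy of $\Lat$ in $B_r(x)$, then $b(x)\le Ce^{-r}$.
\end{lemma}

\begin{proof}
Count layers from that of $x$, and call the $k$-th one aligned if it has a point on the normal line through $x$. An aligned layer contributes more to the sum than a non-aligned one, by the amount
\begin{align*}
J_k=\frac{4\pi}{\sqrt3}\sum_{\xi\in2\pi\mathcal T^*\setminus\{0\}}\frac{e^{-|k|q\sqrt{2/3}}}{q}\,(1-\cos\xi\cdot z_0),\qquad q=\sqrt{|\xi|^2+\kappa^2}>7 .
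\end{align*}
Thus $0<J_{k+1}\le e^{-5}J_k$ for $k\ge1$, and $c\le J_2\le C$. Consecutive layers are never both aligned. So on each side the $i$-th aligned layer has index at least $2i$, with equality for $\Lat$. This gives the bounds on $b$. It also gives $b(x)\ge J_2-J_3\ge c$ if $x$ has a cubic neighbor in $\mathcal B_x$ outside its own layer.

Let $y$ be cubic with $\bar d(y)$ small, and take a tetrahedron at $y$. If it has a hexagonal vertex $x$, then $b(x)\ge c$. If not, $b(y)\ge c$. Hence $h\le C(\bar b+\bar d)$.
\end{proof}

In the rest of this section $X$ is finite and $\phi=\Phi(\cdot/L)$, with $0\le\Phi\in C_c^\infty(\R^3)$ and any $L\ge1$. The symbol $\mathcal R$ stands for terms bounded by $C_{\kappa,\Phi}(H(X)/L+L)$. We also allow $\phi\equiv1$, and then $\mathcal R=0$. For a kernel $W'$ we put
\begin{align*}
I_\phi(W')=\iint\phi(x)\rho(x)\,W'(z)\,v(x+z)\,dz\,dx .
\end{align*}

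\begin{proposition}\label{prop:energy}
We have
\begin{align}\label{eq:expansion}
\Big|\sum_x\phi\,(e-b)-I_\phi(W)\Big|\le C\kappa^{-1}\sum_x\phi\,d+\mathcal R .
\end{align}
If $W'$ is even, $0\le W'\le W$, and $\int W'\ge C\int|\nabla W'|$ for a large enough $C$, then
\begin{align}\label{eq:coercive}
I_\phi(W')\ge c\Big(\int W'\Big)\sum_x\phi\,d-\mathcal R .
\end{align}
\end{proposition}

\begin{proof}
Note that $\int W=4\pi\kappa^{-2}$ and $\int|\nabla W|=8\pi\kappa^{-1}$.

\step{1}{Splitting of the potential} Fix a radial Schwartz function $\eta$ whose Fourier transform is supported in $B_1$ and equals $1$ near $0$. Poisson summation, first in the layers and then across them, gives $\sum_{y\in\mathcal B}\eta(\cdot-y)\equiv\sqrt2$ for every Barlow packing $\mathcal B$. It follows that
\begin{align}\label{eq:gradeta}
|\nabla\eta*\mu|\le Cd^* .
\end{align}
Indeed, within distance $1$ of $X$ this is \eqref{eq:compare}. Elsewhere it holds because the nearest atom is not regular.

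Write $W=K+S$ with $K=\eta*W$. Then $\hat S=4\pi(1-\hat\eta)/(|\xi|^2+\kappa^2)$. Hence $\int S=0$ and $|S|\le C/|z|$, and $S,\nabla S$ decay faster than any power, uniformly in $\kappa$. The function $U=\sqrt2\int W-K*\mu$ would vanish if $X$ were a Barlow packing. Applying \eqref{eq:compare} to $S$, we therefore get
\begin{align}\label{eq:site}
e(x)=U(x)+b(x)+O(d^*(x)).
\end{align}

\step{2}{Proof of \eqref{eq:expansion}} Since $U=K*v-K*(\mu-\rho)$,
\begin{align*}
\langle\mu,\phi U\rangle=I_\phi(W)-\langle\phi\rho,S*v\rangle+\langle\mu-\rho,f\rangle,\qquad f=\phi U-K*(\phi\rho).
\end{align*}
Lemma \ref{lem:density}(ii) and $\int S=0$ give $|S*v|\le Cd^*$. By \eqref{eq:gradeta},
\begin{align*}
|\nabla U|\le C\min\{\kappa^{-1},W*d^*\},\qquad|\nabla^2U|\le C|\nabla W|*d^* .
\end{align*}
Furthermore, $\nabla^2K*(\phi\rho)=\nabla K*(\phi D\rho)+K*(\nabla\phi\otimes D\rho+\rho\nabla^2\phi)$.

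All kernels involved have finite first moments, so moving $\phi$ across a convolution produces a term $\mathcal R$. We obtain $|\nabla f|\le C\kappa^{-1}\phi+C_{\kappa}\|\nabla\phi\|_\infty$ and
\begin{align*}
\sum_x\sup_{B_{R_0}(x)}|\nabla^2f|\le C\kappa^{-1}\sum_x\phi\,d+\mathcal R .
\end{align*}
Now \eqref{eq:expansion} follows from Lemma \ref{lem:density}(iii) and \eqref{eq:site}.

\step{3}{Proof of \eqref{eq:coercive}} Lemma \ref{lem:density}(ii) gives $\int\rho(x)v(x+z)\,dx\le C(1+|z|)D(X)$. We may therefore symmetrize:
\begin{align*}
2I_\phi(W')\ge\int\phi\,\big(\rho\;W'*v+v\;W'*\rho\big)-\mathcal R .
\end{align*}
The two convolutions add up to $\sqrt2\int W'$ and have Lipschitz constants at most $\sqrt2\int|\nabla W'|$. So on each ball $B_{R_0}(x)$ one of them is everywhere at least $\frac12\int W'$. We conclude by Lemma \ref{lem:density}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cryst}]
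For small $\kappa$ we can take $W'=W$. Proposition \ref{prop:energy} and Lemma \ref{lem:stack} then yield
\begin{align}\label{eq:localized}
\sum_x\phi\,e\ge c\sum_x\phi\,(\kappa^{-2}d+h)-\mathcal R .
\end{align}
The theorem is the case $\phi\equiv1$.
\end{proof}

\section{Coarse-graining analysis and the Wulff crystal}\label{sec:coarse}

In this section we prove Theorems \ref{thm:coarse} and \ref{thm:main}. We use two purely geometric statements, which are proved in Section \ref{sec:rigidity}. In both, $X_n$ are packings and $r_n\to\infty$.

\begin{proposition}[Rigidity of grains]\label{prop:grain}
Let $U$ be bounded, open and convex, and let $0<\eps<\frac12$. There is $\delta>0$ with the following property. Assume $H(X_n,(r_nU)_{R_0})\le\delta r_n^2$ and $u_{X_n}(r_n\cdot)\to u$ in $L^1(U)$. Then $u$ takes a single value $u_0$ outside a set of measure $\eps|U|$. If $u_0\ne0$, then along a subsequence there are copies $\Lat_n$ of $\Lat$, with orientations tending to $u_0$, such that all but $\eps r_n^3$ points of $X_n$ and of $\Lat_n$ in $r_nU$ lie within $\eps$ of the other set.
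\end{proposition}

\begin{proposition}[Grain boundaries]\label{prop:boundary}
For every $\Lambda\ge1$ the following holds for all small enough $\lambda>0$. Assume that $u_{X_n}(r_n\cdot)$ converges in $L^1$ to constants $u^+,u^-\in\mathcal O$ on two complementary halves of $B_1$, and that
\begin{align*}
D(X_n,B_{2r_n})\le\lambda r_n^2,\qquad H(X_n,B_{2r_n})\le\Lambda\lambda^{-1}r_n^2 .
\end{align*}
Then $u^+=u^-$.
\end{proposition}

We first estimate the anisotropy. The lower bound uses the flux argument for planar interfaces that is familiar from nonlocal phase transition models, cf.\ \cite{AB}.

\begin{lemma}\label{lem:aniso}
For small $\kappa$ we have $|\varphi_0-4\pi\kappa^{-3}|\le C\kappa^{-1}$ on $\mathbb S^2$. Hence the same holds for $\varphi$.
\end{lemma}

\begin{proof}
The integral of $W$ over the plane $\{z\cdot\nu=t\}$ is $2\pi\kappa^{-1}e^{-\kappa|t|}$. In particular, $2\int W(z)(z\cdot\nu)^+dz=4\pi\kappa^{-3}$.

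Take a competitor in \eqref{eq:cell} with energy at most $C_\kappa T^2$, and let $X$ be its part in $Q^\nu_{3T}$. Then $H(X)\le C_\kappa T^2$ by Theorem \ref{thm:cryst}. Let $L=T$ and $\chi_{Q_1^\nu}\le\Phi\le\chi_{Q_{1+\eps}^\nu}$. Then $\mathcal R=O(T)$, and $\sum\phi e$ differs from the energy of the competitor by at most $C_\kappa\eps T^2+o(T^2)$. Wherever $X$ agrees with the half crystal within distance $R_0$, and $|x\cdot\nu|>R_0$, we have $\rho=\sqrt2\chi_{\{x\cdot\nu<0\}}$.

\step{1}{Lower bound} Let $W'=W\,(1-|z\cdot\nu|/l)^+$ with a large constant $l$. If $\kappa l\le1$, then
\begin{align*}
\int W'\ge\frac l\kappa,\qquad\int|\nabla W'|\le\frac{12\pi}\kappa,\qquad\int W'|z\cdot\nu|\le\frac{Cl^2}\kappa .
\end{align*}
By \eqref{eq:coercive}, $I_\phi(W')$ absorbs the error in \eqref{eq:expansion}. Thus $\sum\phi e\ge I_\phi(W-W')-O(T)$. For fixed $z$,
\begin{align*}
\int_{Q_T^\nu}\rho(x)v(x+z)\,dx\ge\sqrt2\int_{Q_T^\nu}\big(\rho(x)-\rho(x+z)\big)\,dx=2(z\cdot\nu)T^2+O(T),
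\end{align*}
because the middle integral depends only on $\rho$ near $\partial Q_T^\nu$. Fatou's lemma and $\eps\to0$ give the lower bound.

\step{2}{Upper bound} Take the half crystal itself. Then $\sum\phi(b+d)\le CT^2$ by Lemma \ref{lem:stack}. For each $z$,
\begin{align*}
\int\phi(x)\rho(x)v(x+z)\,dx\le(1+\eps)^2T^2\big(2(z\cdot\nu)^++C\chi_{\{|z\cdot\nu|\le2R_0\}}\big)+C(1+|z|)^2T .
\end{align*}
Indeed, up to lateral errors, the inequality of Step 1 is an equality if $z\cdot\nu>2R_0$, and the integrand vanishes if $z\cdot\nu<-2R_0$. We integrate against $W$ and use \eqref{eq:expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coarse}]
We pass to subsequences without further mention.

\step{1}{Compactness} Theorem \ref{thm:cryst} gives $H(X_N)=O(L^2)$. By \eqref{eq:basic}, $u_{X_N}(L\,\cdot)\to u\in BV$, and the measures $L^{-2}\sum f(x)\delta_{x/L}$ for $f=e,d,h$ have limits $\mathfrak e,\mathfrak d,\mathfrak h$. By \eqref{eq:localized},
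\begin{align}\label{eq:measures}
\mathfrak e\ge c(\kappa^{-2}\mathfrak d+\mathfrak h).
\end{align}
Only $O(L^2)$ atoms are not hexagonal, and the others have cells of volume $2^{-1/2}+O(\bar d)$. Hence $\mu_N\overset*\rightharpoonup\chi_{\{u\ne0\}}dx$.

Take $\delta$ from Proposition \ref{prop:grain} for $U=B_1$ and $\eps=\frac14$. The set $\Sigma$ of points $x$ with $\liminf_{s\to0}s^{-2}\mathfrak h(B_{2s}(x))\ge\delta/2$ has finite $\Ha$-measure. Any other point is the center of arbitrarily small balls on three quarters of which $u$ is constant. Such a point is not in the reduced boundary of any superlevel set of a component of $u$. By the coarea formula, $Du$ is concentrated on $\Sigma$. So $u$ is a polycrystal by \cite[Theorem 4.23]{AFP}.

\step{2}{Liminf inequality at grain boundaries} We use the blow-up method \cite{FM2}. At $\Ha$-a.e.\ jump point of $u$, the blow-ups of $\mathfrak e,\mathfrak d,\mathfrak h$ are finite multiples of the area measure on the tangent plane. Let $\theta$ be the density of $\mathfrak e$. A diagonal argument gives translates $X_n$ of our packings and lengths $r_n\to\infty$ along which the rescaled orientation fields and the three rescaled measures converge to these blow-ups.

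Suppose the point lies in $J$ and $\theta<\beta\kappa^{-1}$. By \eqref{eq:measures}, the hypotheses of Proposition \ref{prop:boundary} hold with $\lambda=C\beta\kappa$ and $\Lambda=(C\beta)^2$. For small $\kappa$ this contradicts $u^+\ne u^-$.

\step{3}{Liminf inequality at the free surface} Now let the point lie in $\partial^*\Omega_i\cap\partial^*\Omega$. We may assume $R_i=I$, and we write $\nu=\nu_\Omega$. Apply Proposition \ref{prop:grain} to sets exhausting the lower half of $Q_2^\nu$. After rotations tending to the identity, we find translates $\Lat_n$ of $\Lat$ and $\eps_n\to0$ such that all but $o(r_n^3)$ atoms and sites in the lower half of $Q^\nu_{2r_n}$ are matched within $\eps_n$. The upper half contains $o(r_n^3)$ atoms.

Fix a small $\eps>0$. By averaging, choose $s_n\in[\eps r_n,2\eps r_n]$ such that only $o(r_n^2)$ unmatched atoms and sites lie within distance $10$ of $\{x\cdot\nu=-s_n\}$, and only $o(r_n^2)$ atoms lie within distance $10$ of $\{x\cdot\nu=s_n\}$. Let $\Pi=Q^\nu_{(1-\eps)r_n}\cap\{|x\cdot\nu|\le s_n\}$. We build a competitor $X_n'$ as follows.
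\begin{itemize}
\item Outside $\Pi$, take $\Lat_n\cap\{x\cdot\nu<0\}$.
\item Take the atoms of $X_n$ in $\Pi$, where a matched atom counts as inside if its site is. Shift them by $\sqrt{\eps_n}\,\nu$.
\item Of these atoms, delete those within distance $3$ of the lateral faces, and the unmatched ones within distance $3$ of the bottom.
\end{itemize}

Every bond of $\Lat_n$ that crosses the bottom has $\nu$-component at least $c_\nu>0$. After the shift its length is at least $1+c_\nu\sqrt{\eps_n}-\eps_n>1$. So $X_n'$ is a packing, admissible in \eqref{eq:cell} for $T=r_n$.

In $\Pi'=Q^\nu_{(1-2\eps)r_n}\cap\{|x\cdot\nu|<\eps r_n/2\}$ the site energies of $X_n$ and $X'_n$ agree up to exponentially small errors. Near $Q^\nu_{r_n}\setminus\Pi'$, the sum of $h$ over $X_n'$ is $O(\eps r_n^2)+o(r_n^2)$. By \eqref{eq:basic} we obtain $\varphi_0(\nu)\le\theta+O(\eps)$. This proves ii).

\step{4}{Limsup inequality} Approximate $\Wu$ by a polyhedron $P=\bigcap_j\{x\cdot\nu_j\le\varphi_0(\nu_j)\}$ with faces $F_j$. Then $\sum_j\varphi_0(\nu_j)\Ha(F_j)=3|P|$.

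For each face take a large $T$ and an almost optimal competitor in \eqref{eq:cell}. Start from $\Lat\cap sP$, with $s\to\infty$. Along $sF_j$ insert disjoint translates of the part of the competitor in $Q_T^{\nu_j}$. Choose the translations so that the lattices agree and the centers lie within bounded distance of a square grid of spacing $T+C$ in $sF_j$. Near the boundaries of the cubes both configurations are subsets of $\Lat$, so the result is a packing.

By the exponential decay of $W$, each cube contributes the energy of its competitor up to $o(T^2)$, and the edges of $sP$ contribute $O(s)$. The number of atoms is $\sqrt2s^3|P|+O(s^2)$. Choose $s$ so that this falls short of $N$ by $O(L^2)$. Add the missing atoms far away as a ball of $\Lat$, at cost $O(L^{4/3})$. The energy is then at most $(3|P|^{1/3}+\eps)L^2$ with $\eps$ arbitrarily small. A diagonal argument gives iii).
\end{proof}

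\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m=3|\Wu|^{1/3}$ and $P_i(A)=\int_{\partial^*A}\varphi(R_i^T\nu)\,d\Ha$. The Wulff theorem \cite{FM1} states that $P_i(A)\ge m|A|^{2/3}$, with equality only for translates of dilates of $R_i\Wu$. By Lemma \ref{lem:aniso}, for small $\kappa$ we have $\max\varphi\le2\min\varphi$ and $\max\varphi-\min\varphi\le\omega:=C\kappa^{-1}$ on $\mathbb S^2$. We fix $\beta$ so that $\beta\kappa^{-1}=40\omega$.

\step{1}{Single crystals are optimal} Let $\mathcal F$ be the total mass of the right side in Theorem \ref{thm:coarse} ii). We claim that $\mathcal F\ge m|\Omega|^{2/3}$, with equality only for a single grain of Wulff shape.

By scaling, assume $|\Omega|=1$ and $\mathcal F\le m$. Let $\Omega_1$ be a largest grain and $A=\Ha(\partial^*\Omega\setminus\partial^*\Omega_1)$. Then
\begin{align*}
P_1(\Omega)\ge m\ge\mathcal F\ge P_1(\Omega)-\omega A+40\omega\Ha(J).
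\end{align*}
So $40\Ha(J)\le A\le\sum_{i\ge2}P_i(\Omega_i)/\min\varphi$. Consequently
\begin{align*}
m\ge\mathcal F\ge\sum_iP_i(\Omega_i)-2\max\varphi\;\Ha(J)\ge m|\Omega_1|^{2/3}+\frac9{10}m\sum_{i\ge2}|\Omega_i|^{2/3}.
\end{align*}
For $i\ge2$ we have $|\Omega_i|^{2/3}\ge2^{1/3}|\Omega_i|$, and $\frac9{10}2^{1/3}>1$. Hence $\Omega=\Omega_1$, and the claim follows.

\step{2}{No loss of mass} Let $m_*=\liminf_NL^{-2}\inf_{\#X=N}E(X)$. Then $m_*\le m$ by Theorem \ref{thm:coarse} iii). Also $m_*>0$, by Theorem \ref{thm:cryst}, \eqref{eq:basic} and the isoperimetric inequality.

Take any sequence with $L^{-2}E(X_N)\to m_*$. A set of bounded perimeter and volume close to $1$ fills a definite part of some unit ball; this is the nucleation lemma of \cite{CKL}. After translations we may thus assume that the limit has volume $|\Omega|\in(0,1]$. For every $s$,
\begin{align*}
E(X_N)=E(X_N,B_{sL})+E(X_N\setminus B_{sL})-\sum_{x\notin B_{sL},\,y\in B_{sL}}W(x-y).
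\end{align*}
Average over $s\in[S,S+1]$. The last sum then contributes at most $(C_\kappa|\Omega\setminus B_{S-1}|+o(1))L^2$. Letting $N\to\infty$ and then $S\to\infty$ gives
\begin{align*}
m_*\ge\mathfrak e(\R^3)+m_*(1-|\Omega|)^{2/3}\ge m|\Omega|^{2/3}+m_*(1-|\Omega|)^{2/3}.
\end{align*}
By strict concavity, $|\Omega|=1$ and $m_*=\mathfrak e(\R^3)=m$. Together with Theorem \ref{thm:coarse} iii), this proves the energy expansion.

\step{3}{Conclusion} Step 2 applies to every subsequence of almost minimizers. By Step 1, the limit is a single grain of Wulff shape and $\mathfrak e$ is concentrated on $\partial\Omega$. By \eqref{eq:measures}, $\mathfrak h$ vanishes in the interior of $\Omega$. Apply Proposition \ref{prop:grain} to convex sets exhausting $\Omega$, with $\eps\to0$. All but $o(N)$ atoms then lie within $o(1)$ of a copy of $\Lat$ whose orientation tends to that of the grain. We map this copy onto $\Lat$ and center the cluster by a vector of $\Lat_0$.
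\end{proof}

\section{General rigidity results}\label{sec:rigidity}

Let $\Gamma\subset\R^3$ be a Bravais lattice, and let $\|\cdot\|$ be the distance to $0$ in $\R^3/\Gamma$. A \emph{piecewise isometry} is a map $Y\colon Z\to\R^3/\Gamma$, where $Z$ is a locally finite union of convex polyhedra, on each of which $Y$ is an isometry of $\R^3$ taken modulo $\Gamma$. Its cost in a set $A$ is
\begin{align*}
\mathcal J(Y,A)=\Ha(\partial Z\cap A)+\int_{A\cap\{\text{inner faces}\}}\big(\|[Y]\|+|[\nabla Y]|\big)\,d\Ha ,
\end{align*}
where brackets denote jumps. Outside $Z$ we set $\nabla Y=0$ and $\|Y-g\|=1$ for any $g$. The map $Y$ need not lift to $\R^3$, so dislocations are allowed.

\begin{theorem}[Rigidity modulo a lattice]\label{thm:rigidity}
Let $U$ be bounded, open and convex, and let $\eps>0$. There is $\delta=\delta(\Gamma,U,\eps)>0$ with the following property. If $r\ge1$, $|Z\cap rU|\ge\frac14|rU|$ and $\mathcal J(Y,rU)\le\delta r^2$, then there is an isometry $g$ of $\R^3$ such that
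\begin{align*}
\fint_{rU}\|Y-g\|\le\eps .
\end{align*}
Suppose moreover that along a sequence of such maps $r_n\to\infty$, $\nabla g_n\to R$ and $\nabla Y_n(r_n\cdot)\to A$ in $L^1(U)$. Then $A=R$ outside a set of measure $C_\Gamma\eps|U|$.
\end{theorem}

\begin{proof}
For $G$ in the dual lattice $\Gamma^*$ write $e_G(F)=e^{2\pi iG\cdot F}$.

\step{1}{A conservation law} Let $g$ be an isometry and $\psi_G=\chi_Z\,e_G(Y-g)$. Inside each polyhedron,
\begin{align}\label{eq:law}
\nabla\psi_G=2\pi i\,\psi_G(\nabla Y-\nabla g)^TG,\qquad\operatorname{div}\big(\psi_G(\nabla Y+\nabla g)^TG\big)=0 .
\end{align}
The second identity holds because $|\nabla Y^TG|=|\nabla g^TG|$. In all of $\R^3$, both identities hold up to measures bounded by $C_G\,\mathcal J(Y,\cdot)$.

In the situation of the last assertion, let $m_G$ be a weak limit of $\psi_G^n:=\psi_G(r_n\cdot)$. After rescaling, the first identity gives
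\begin{align}\label{eq:freq}
m_G\,(A-R)^TG=0 .
\end{align}
Since $\fint_U|m_G-1|\le C_G\eps$, that assertion follows by letting $G$ run through a basis.

In Steps 2--5 we prove the following claim, for a small $\eps_0=\eps_0(\Gamma)$.

\smallskip
\emph{Claim. Let $r_n\to\infty$ and $\mathcal J(Y_n,r_nU)=o(r_n^2)$. If $\fint_{r_nB}\|Y_n-g_n\|\le\eps_0$ for a fixed ball $B\subset U$ and isometries $g_n$, then $\inf_g\fint_{r_nU}\|Y_n-g\|\to0$.}
\smallskip

\step{2}{Almost orthogonality} We pass to subsequences and, after an orthogonal change of variables, assume $\nabla g_n\to I$. The total variation of $\nabla Y_n(r_n\cdot)$ tends to zero, so this field converges to a constant. By \eqref{eq:freq} the constant is $I$. In particular, $Z_n$ asymptotically fills $r_nU$. Let $(\vartheta_x)_{x\in U}$ be the Young measure of $F_n=(Y_n-g_n)(r_n\cdot)$, so that $m_G(x)=\int e_G\,d\vartheta_x$.

By \eqref{eq:law}, $G\cdot\nabla\psi_G^n$ is the sum of a term tending to zero in $H^{-1}$ and a measure tending to zero. It is bounded in $W^{-1,\infty}$. By Murat's lemma \cite{Mu} it tends to zero in $H^{-1}_{\rm loc}$. Hence
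\begin{align}\label{eq:transport}
G\cdot\nabla m_G=0\quad\text{in }U.
\end{align}
Moreover, for $\zeta\in C_c^\infty(U)$, the Fourier transform of $\zeta(\psi_G^n-m_G)$ tends to zero in $L^2$ outside any conical neighborhood of the plane $G^\perp$.

Fix a basis $G_1,G_2,G_3$ of $\Gamma^*$, and let $\mathcal G=\{\sum k_jG_j\colon|k_j|\le M\}$. A plane contains at most $(2M+1)^2$ points of $\mathcal G$. So, if the cones are narrow, every frequency lies in at most that many of them. We apply Plancherel's theorem and the Cauchy--Schwarz inequality and let $n\to\infty$. Since $\zeta$ is arbitrary, for fixed $|c_G|\le1$ and a.e.\ $x$ we get
\begin{align}\label{eq:variance}
\operatorname{Var}_{\vartheta_x}\Big(\sum_{G\in\mathcal G}c_Ge_G\Big)\le(2M+1)^2\sum_{G\in\mathcal G}\operatorname{Var}_{\vartheta_x}(e_G).
\end{align}

\step{3}{Concentrated Young measures are Dirac masses} In this step constants depend on $\Gamma$ but not on $M$. Let
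\begin{align*}
\Theta=\sum_{G\in\mathcal G}\Big(1,\frac{k_1}M,\frac{k_2}M,\frac{k_3}M\Big)e_G,\qquad\varrho(F,F')=\min\{1,M\|F-F'\|\}.
\end{align*}
There is $c_1>0$ such that
\begin{align}\label{eq:Theta}
|\Theta(F)-\Theta(F')|\ge cM^3\varrho(F,F')\qquad\text{whenever }\|F'\|\le c_1/M .
\end{align}
To see this, fix a small $c_0$. On $\{\|F\|\le c_0/M\}$, the imaginary part of the last three components has a positive definite Jacobian of size $M^4$ in the coordinates $G_j\cdot F$. Outside this set the first component, a Dirichlet kernel, is at most $(1-c)\#\mathcal G$. At $F'$ it is at least $(1-c/2)\#\mathcal G$, provided $c_1\ll c_0$.

Let $F,F'$ be independent with law $\vartheta_x$, and assume that the event $\mathcal A=\{\|F'\|\le c_1/M\}$ has probability at least $\frac12$. The triangle inequality gives $\mathbb E[\varrho^2]\le8\,\mathbb E[\varrho^2\chi_{\mathcal A}]$. Since $|e_G(F)-e_G(F')|\le C\varrho$ on $\mathcal G$, \eqref{eq:variance} and \eqref{eq:Theta} yield
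\begin{align*}
cM^6\,\mathbb E[\varrho^2]\le CM^5\,\mathbb E[\varrho^2].
\end{align*}
Fix $M$ large. Then $\vartheta_x$ is a Dirac mass. If $\eps_0<c_1/(2M)$, it follows that the set $U_0$ of points where $\vartheta_x$ is a Dirac mass has positive measure.

\step{4}{Propagation} Let $x_0$ be a density point of $U_0$, let $x_1\in U$, and let $s$ be small. Every open cone contains a basis of $\Gamma^*$: complete a primitive vector of the cone to a basis, and add large multiples of it to the other two vectors. So there is a basis $G_1',G_2',G_3'$ such that each line $x_1+\R G'_j$ passes within $s$ of $x_0$.

Outside $U_0$ we have $|m_{G'_j}|<1$ for some $j$. By \eqref{eq:transport}, this property is invariant along $G_j'$. Hence
\begin{align*}
|B_s(x_1)\setminus U_0|\le3|B_{2s}(x_0)\setminus U_0|=o(s^3).
\end{align*}
So $U\setminus U_0$ is a null set, and $F_n$ converges in measure to a map $F$.

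\step{5}{Identification of the limit} By \eqref{eq:transport}, $G\cdot F$ is constant along $G$ for each $G\in\Gamma^*$. Use coordinates $x=\sum t_jG_j$ and set $f_j=G_j\cdot F\in\R/\Z$. Then $f_j$ does not depend on $t_j$, and the choice $G=G_i+G_j$ gives
\begin{align*}
f_i(x+sG_j)-f_i(x)=f_j(x)-f_j(x+sG_i).
\end{align*}
The right side does not depend on $t_j$. So the measurable function $f_i$ is affine in each variable separately, and is therefore locally a real polynomial modulo $1$.

The symmetric gradient of the resulting polynomial lift of $F$ vanishes, again by \eqref{eq:transport}. Thus $F(x)=\Xi x+F_0$ on $U$, with $\Xi$ skew-symmetric. The isometries $p\mapsto g_n(e^{\Xi/r_n}p)+F_0$ prove the Claim.

\step{6}{Growth from the atomic scale} Suppose the theorem fails along a sequence with $\delta_n\to0$. On domains of bounded size, and with cost $o(r^2)$, rigidity follows from the Poincar\'e inequality, applied first to $\nabla Y$ and then, by \eqref{eq:law}, to $\psi_G$. So $r_n\to\infty$.

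By the weak-type maximal inequality there are $t>0$ and points $p_n$, interior to polyhedra of $Z_n$, such that $B_{2tr_n}(p_n)\subset r_nU$ and
\begin{align*}
\mathcal J(Y_n,B_s(p_n))\le C_U\delta_ns^3/r_n\qquad\text{for all }s\le tr_n .
\end{align*}
The function $a_n(s)=\inf_g\fint_{B_s(p_n)}\|Y_n-g\|$ is continuous and vanishes for small $s$. Suppose that $a_n(s_n)=\eps_0/2$ for some $s_n\le tr_n$ and infinitely many $n$. Then the Claim for the unit ball, or the bounded case, gives $a_n(s_n)\to0$, which is absurd. Hence $a_n(tr_n)<\eps_0/2$ for large $n$. Along a subsequence $p_n/r_n$ converges, and the Claim for $U$ gives a contradiction.
\end{proof}

\subsection*{From packings to piecewise isometries}
Let $\Pa$ be a finite set of patterns and let $\tau>0$ be small, depending on $\Pa$. For a regular atom $x$ there is at most one rotation $A_x$ with $|A_x-I|<\tau$ and $\hat P_x:=A_xP_x\in\Pa$. For $t\in(\tau/4,\tau/2)$, let $X^{\Pa}$ be the set of atoms with $|A_x-I|<t$.

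Let $x\in X^{\Pa}$ have small $\bar d(x)$, and let $x'$ be a neighbor of $x$. By Lemma \ref{lem:local}, some rotation within $C\bar d(x)$ of $A_x$ maps $P_{x'}$ to a pattern $P'$ that shares a hexagon with $\hat P_x$. We choose $t$ by averaging. Then, apart from $C_{\Pa}D$ \emph{exceptional} pairs $(x,x')$ with $x\in X^{\Pa}$, the quantity $\bar d(x)$ is small and $P'\in\Pa$ implies $x'\in X^{\Pa}$. Here $D$ is the total defect in the region under consideration.

If $\bar d(x)$ is small, every cell adjacent to $\V(x)$ belongs to a neighbor of $x$ or to a neighbor of a neighbor. So perimeters and jumps can be estimated by counting pairs of neighbors.

\begin{proof}[Proof of Proposition \ref{prop:grain}]
By \eqref{eq:basic}, $|Du|(U)\le C\delta$. If $u$ vanishes on at least half of $U$, the relative isoperimetric inequality gives the statement with $u_0=0$. Otherwise, by the Poincar\'e inequality, we may rotate so that $u$ is close to $[I]$ on most of $U$.

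Let $\Pa$ consist of the two patterns of $\Lat$, and let $y(P)$ be a point of $\Lat$ with pattern $P$. On the cell of each $x\in X_n^{\Pa}$ define
\begin{align*}
Y_n(p)=y(\hat P_x)+A_x(p-x)\quad\text{modulo }\Lat_0 .
\end{align*}
A non-exceptional pair can leave $X_n^{\Pa}$ only at a cubic atom. Between neighbors in $X_n^{\Pa}$ the jumps of $Y_n$ and $\nabla Y_n$ are $O(\bar d)$. Thus $\mathcal J(Y_n,r_nU)\le C\delta r_n^2$, and $\nabla Y_n(r_n\cdot)$ is compact in $L^1$.

Apply Theorem \ref{thm:rigidity} with a much smaller $\eps$. Its second part gives the statement on $u$. Its first part shows that most atoms are close to $\Lat_n=g_n^{-1}\Lat$, because $Y_n-g_n$ is Lipschitz on each cell. These atoms have density almost $\sqrt2$, so most sites are occupied.
\end{proof}

In Proposition \ref{prop:boundary} the cubic atoms are too numerous to be cut out. The following lemma limits the twinning that they can cause.

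\begin{lemma}[Twin planes do not cross]\label{lem:cross}
Let $0<\alpha\le\pi/6$. Suppose that a cube $Q$ of side $l\ge1$ contains at least $l^3/250$ hexagonal atoms whose axes make an angle at most $\alpha/4$ with $e_3$. Then $Q$ contains at most $C_\alpha l\,D(X,C_\alpha Q)$ hexagonal atoms whose axes make an angle at least $\alpha/2$ with $e_3$.
\end{lemma}

\begin{proof}
Constants may depend on $\alpha$, and we fix $\eps\ll\alpha$. We may assume $D:=D(X,CQ)\le cl^2$. After subdividing the two classes of atoms, we may also assume that their axes lie within $\eps$ of vectors $n_1$ and $n_2$, and that the first class has at least $cl^3$ elements. The lines spanned by $n_1,n_2$ make an angle at least $\alpha/5$.

\step{1}{Walks in a layer} Let $w\perp n_i$ be a unit vector, and start at a hexagonal atom with axis close to $n_i$. At each step, move to one of the two atoms of its hexagon that lie on either side of the direction $w$. Choose the one that keeps the coordinate along $n_i\times w$ within $2$ of its initial value. Each step advances by at least $\frac14$ along $w$.

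The walk \emph{fails} as soon as the sum of $\bar d$ over the visited atoms exceeds $\eps$. Otherwise it ends after $Cl$ steps. Before it fails it visits only hexagonal atoms, with axes within $O(\eps)$ of $n_i$. After $j$ steps it is thus within $2+O(\eps j)$ of a straight ray.

Consider two walks with the same $w$ that reach the same atom. Traced backwards, they stay in the same layer by Lemma \ref{lem:local}, and hence within bounded distance of each other. So each atom is reached from at most $Cl$ starting points. The number of failing walks is therefore at most $Cl$ times the total defect near the region that they visit.

\step{2}{Slicing} Let $n$ be a unit vector orthogonal to $n_1$ and $n_2$. Cut $CQ$ into slabs of width $2$ orthogonal to $n$, and let $D_k$ be the defect near the $k$-th slab. For most atoms of the first class, neither of the walks in the directions $\pm n$ fails. Hence each slab meeting $Q$ contains at least $cl^2$ hexagonal atoms with axes within $O(\eps)$ of $n_1$.

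If $D_k>cl$, the slab contains at most $ClD_k$ atoms. If $D_k\le cl$, then for one of the atoms just found neither walk in the directions $\pm n\times n_1$ fails. Suppose the same were true for an atom of the second class in the slab and the directions $\pm n\times n_2$. The projections of the two paths along $n$ would cross. We would find two hexagonal atoms at bounded distance, with small $\bar d$ and with axes at an angle at least $\alpha/6$. This contradicts Lemma \ref{lem:local}.

So every atom of the second class in the slab has a failing walk, and there are at most $ClD_k$ of them. We sum over $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
Assume $u^+=[I]$, and write $D,H$ for the defects in $B_{2r_n}$. Let $\eta>0$ be a small absolute constant, and set
\begin{align*}
l=\frac\Lambda{\eta\lambda},\qquad K=\Big\lceil\frac\Lambda{\eta^2}\Big\rceil,\qquad\text{so that}\qquad\frac Hl\le\eta r_n^2,\quad\frac{lD}K\le\eta r_n^2 .
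\end{align*}

\step{1}{Generations of twins} A \emph{family} is the set of the four patterns, two cubic and two hexagonal, that contain a given hexagon. It is \emph{steep} if the normal of the hexagon makes an angle greater than $\pi/6$ with $e_3$. Each hexagonal pattern lies in one family. Each cubic pattern lies in four, of which at most one is not steep.

Let $\Pa_0$ be the family containing the patterns of $\Lat$. To obtain $\Pa_{k+1}$, add to $\Pa_k$ all families that meet it, and then all non-steep families that meet the result. Each $\Pa_k$ is finite, and every family that meets $\Pa_k$ without being contained in it is steep.

Let $\Gamma$ be the FCC lattice generated by a cubic pattern of $\Pa_0$. A family containing a cubic pattern $P$ lies in $\frac13\operatorname{span}_\Z P$. So all patterns of $\Pa:=\Pa_K$ lie in $3^{-j}\Gamma$ for $j=2K+1$. Since $3$ ramifies in the Eisenstein integers, the only unit vectors in $3^{-j}\Gamma\cap e_3^\perp=3^{-j}\mathcal T$ are those of $\mathcal T$. Hence the axes of the hexagonal patterns in $\Pa\setminus\Pa_0$ make an angle at least $\alpha=\alpha(K)>0$ with $e_3$.

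Form $X_n^{\Pa}$ with $\tau\ll\alpha$. Let $X^k$ be the set of its atoms with $\hat P_x\in\Pa_k$, and $X^*$ the set of hexagonal atoms in $X^0$. Let $N_k$ be the set of hexagonal atoms in $X^{k+1}\setminus X^k$ whose family is steep. A non-exceptional pair that leaves $X^k$, with $k<K$, ends in $N_k$. Indeed, $\Pa_k$ is a union of families, and neighboring cubic atoms of a Barlow packing have the same pattern.

\step{2}{Choice of a cut} Tile space by cubes $Q$ of side $l$, and consider those near $B_{r_n}$. Call $Q$ \emph{full} if it contains at least $l^3/2$ atoms of $X^*$. Apply Lemma \ref{lem:cross} to $5Q$ with the angle $\pi/6$. The disjoint sets $N_k$ then have altogether at most $ClD$ atoms in the cubes $5Q$ with $Q$ full, where $C$ is absolute. Fix $k<K$ for which $N_k$ has at most $ClD/K$ atoms there.

Let $Q$ be full, and assume the following:
\begin{itemize}
\item $5Q$ contains at most $cl^2$ exceptional pairs and atoms of $N_k$;
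\item $H(X_n,5Q)\le cl^3$ and $D(X_n,C_KQ)\le c_Kl^2$.
\end{itemize}
By the first condition and the isoperimetric inequality, the cells of $X^k$ cover almost all of $3Q$. By the second condition and Lemma \ref{lem:cross} with the angle $\alpha$, at most $l^3/100$ of these atoms lie outside $X^*$. So all cubes adjacent to $Q$ are full.

Let $Z$ be the part of the union of the full cubes that is covered by the cells of $X^k$. Counting the full cubes that violate one of the conditions, we obtain
\begin{align*}
\Ha(\partial Z\cap B_{r_n})\le C\Big(\frac{lD}K+\frac Hl\Big)+C_KD\le(C\eta+C_K\lambda)r_n^2 .
\end{align*}

\step{3}{Conclusion} On $Z\cap\V(x)$ define $Y_n(p)=A_x(p-x)$ modulo $3^{-j}\Gamma$. The jumps of $Y_n$ and $\nabla Y_n$ are $O(\bar d)$, except near the pairs counted above. Dilate domain and target by $3^j$. We obtain a piecewise isometry modulo the fixed lattice $\Gamma$ whose cost in the ball of radius $r=3^jr_n$ is at most $(C\eta+C_K\lambda)r^2$.

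Choose first $\eta$ and then $\lambda$ so small that Theorem \ref{thm:rigidity} applies with $U=B_1$ and $C_\Gamma\eps=\frac1{10}$. In the half of $B_1$ belonging to $u^+$, the rescaled set $Z$ has asymptotically full measure and $\nabla Y_n\to I$. Hence the limit of $\nabla Y_n$ equals $I$ on nine tenths of $B_1$, and so on a part of the other half of positive measure. Since $Z$ lies in full cubes, a fixed fraction of the atoms in that part belongs to $X^*$. Their orientations $[A_x^T]$ tend to $[I]$ in measure. Therefore $u^-=[I]=u^+$.
\end{proof}

\end{document}
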